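# Pathwise Uniqueness for the Stochastic Wave Equation: Osgood's Condition and Lacunary Coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a random field is specified by a stochastic equation, a basic question is whether the driving noise determines the field. We consider this question for the one-dimensional wave equation with multiplicative space-time white noise. For a Hölder noise coefficient that is bounded away from zero, results on uniqueness in law are available, but pathwise uniqueness and the existence of strong solutions have been left open. In this article, we show that pathwise uniqueness holds for all such coefficients with modulus of continuity $\rho$ if and only if $\int_0^1 dh/\rho(h)=\infty$. When the integral converges, we construct a lacunary series with modulus $\rho$, an arbitrarily small multiple of which destroys strong solvability when added to any bounded, uniformly positive Lipschitz coefficient. The perturbed equation has solutions, but two conditionally independent copies driven by the same noise separate immediately with probability one. In particular, no Hölder exponent below one guarantees pathwise uniqueness, even for non-degenerate noise. We illustrate the result with an explicit coefficient that is within an iterated logarithm of the threshold.

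## 1 Introduction

When a vibrating medium is modelled by a stochastic wave equation, it is usually taken for granted that the random forcing determines the displacement. This is true if the noise coefficient $\sigma$ is Lipschitz (Walsh, 1986; Carmona and Nualart, 1988).

For other equations, much less regularity is needed. A scalar diffusion is pathwise unique if $\sigma$ is $1/2$-Hölder (Yamada and Watanabe, 1971), and Barlow (1982) showed that this exponent cannot be lowered even if $\sigma$ is bounded away from zero. For the heat equation with white noise, exponents above $3/4$ suffice (Mytnik and Perkins, 2011) and exponents below $3/4$ do not (Mueller, Mytnik and Perkins, 2014).

Gomez et al. (2017) raised the question of the critical exponent for the wave equation. They studied the model equation $\ddot X=|X|^\alpha\dot B$ and proved non-uniqueness from the zero state for every $\alpha\in(0,1)$; see also Mueller et al. (2019). For the wave equation on an interval, Han (2023) proved uniqueness in law when $\sigma$ is bounded away from zero and has Hölder exponent above $3/4$, and left pathwise uniqueness open. Here we find the exact modulus of continuity needed for pathwise uniqueness in this non-degenerate setting. Our contributions are as follows:

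(a) We show that Osgood's condition on the modulus is necessary and sufficient for pathwise uniqueness, and also for strong existence. Sufficiency is elementary, and the main result is necessity.

(b) When the condition fails, we construct counterexamples arbitrarily close to every bounded, uniformly positive Lipschitz coefficient, including the constants.

(c) For these counterexamples, we show that the failure affects every solution, has probability one, and occurs arbitrarily close to every point of the initial line.

Section 2 describes the equation and a coupling of its solutions. Section 3 introduces the lacunary coefficients and states the results. Section 4 gives an explicit example, and Section 5 closes with a discussion. The proofs are in the Appendix.

## 2 Waves Driven by Multiplicative White Noise

Consider the equation
$$\partial_t^2u=\partial_x^2u+\sigma(u)\dot W,\qquad u(0,\cdot)=u_0,\quad \partial_tu(0,\cdot)=u_1,\tag{1}$$
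on $[0,\infty)\times\mathbb R$, where $W$ is space-time white noise. Throughout, the initial data are deterministic, $u_0$ is locally $1/2$-Hölder, and $u_1$ is locally square integrable. The solution $g$ of the unforced equation is then locally $1/2$-Hölder. Write
$$\mathcal C(t,x)=\{(s,y):0\le s\le t,\ |y-x|\le t-s\},\qquad \Delta_R=\mathcal C(R,0).$$

A *solution* is a continuous adapted field $u$, on a filtered probability space for which $W$ is a white noise, such that
$$u(t,x)=g(t,x)+\frac12\int_{\mathcal C(t,x)}\sigma(u)\,dW.\tag{2}$$
It is *strong* if it is adapted to the completed filtration of $W$. *Pathwise uniqueness* means that any two solutions with the same filtration, noise and initial data agree almost surely.

### 2.1 Twin solutions

Given a solution, let $\Pi(W,\cdot)$ be the conditional law of $u$ given $W$. Draw $W$, and then draw $u$ and $u'$ independently from $\Pi(W,\cdot)$. This is the coupling of Yamada and Watanabe (1971), and we call $u,u'$ the *twins* of the solution. They solve (2) with the same noise and a common filtration (Proposition 1 in the Appendix). They agree almost surely exactly when the solution is strong. Showing that twins differ therefore rules out both strong existence and pathwise uniqueness.

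## 3 Osgood's Condition and Lacunary Coefficients

A *modulus* is a continuous, concave, non-decreasing function $\rho$ on $[0,\infty)$ that vanishes exactly at zero. We say that $\sigma$ has modulus $\rho$ if $|\sigma(x)-\sigma(y)|\le\rho(|x-y|)$ for all $x,y$. Osgood's condition is
$$\int_0^1\frac{dh}{\rho(h)}=\infty.\tag{3}$$

The counterexamples of Mueller, Mytnik and Perkins (2014) and Gomez et al. (2017) compare a non-zero solution with the zero solution, and the latter is built by a time change. Three difficulties arise in our setting:

a. Zero is not a solution, and no time change is available.

b. The difference $\sigma(u)-\sigma(u')$ can vanish when $u\ne u'$, so it has no pointwise lower bound in terms of $|u-u'|$.

c. Multiplicative noise can push a difference towards zero even while its second moment grows; see Swart (2001) for a related effect.

We address these by averaging the coefficient in space, and by constructing an energy for $u-u'$ whose reciprocal decreases.

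### 3.1 Lacunary coefficients

Fix
$$\eta=1/200,\qquad \theta=1+\eta,\qquad h_k=\exp(-\theta^k),\quad k\ge0,$$
so that $h_{k+1}=h_k^{1+\eta}$. Call a positive sequence $(\delta_k)$ *admissible* if
$$\sum_k\delta_k<\infty,\qquad \theta^{-1/2}\le\delta_{k+1}/\delta_k\le\theta^{1/2}.$$
For such a sequence, define
$$\lambda_k=\frac{\theta^k}{\delta_k},\qquad f(x)=\sum_{k\ge0}\lambda_kh_k\cos(x/h_k).\tag{4}$$
A *lacunary coefficient* is a function $\sigma=\sigma_0+f$, with $\sigma_0$ Lipschitz, such that $0<\inf\sigma\le\sup\sigma<\infty$.

The number $\lambda_k$ is the typical slope of $\sigma$ at scale $h_k$. We will show that a difference of about this size grows exponentially at a rate proportional to $\lambda_k$. It then passes from $h_{k+1}$ to $h_k$ in a time of order $\delta_k$, and these times have a finite sum.

We record the regularity of $f$. Admissibility gives $\theta^{1/2}\le\lambda_{k+1}/\lambda_k\le\theta^{3/2}$. Hence
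$$\sum_{j\le k}\lambda_j\le\frac{\lambda_k}{1-\theta^{-1/2}},\qquad \sum_{j\ge k}\lambda_jh_j\le\lambda_kh_k\sum_{i\ge0}\theta^{3i/2}e^{1-\theta^i}.$$
Splitting (4) after its $k$th term gives, with an absolute constant $C_0$,
$$|f(x)-f(y)|\le C_0\big(\lambda_k|x-y|+\lambda_{k+1}h_{k+1}\big),\qquad \sup|f|\le C_0\lambda_0h_0.\tag{5}$$
Since $\lambda_k\le\lambda_0\log^{3/2}(1/h_k)$, every lacunary coefficient is Hölder continuous of every order below one.

### 3.2 Theoretical properties of the lacunary coefficients

The first result makes the growth described above precise.

**Lemma 1 (Separation of Twins).** *There is an absolute constant $N$ with the following property. Let $\sigma$ be a lacunary coefficient, let $R>0$, and put $s_k=N\sum_{j\ge k}\delta_j$. The twins of any solution of (1) satisfy, for all large $k$,*
$$\mathbb P\Big(\max_{(t,x)\in\Delta_R,\ t\le s_k}|u(t,x)-u'(t,x)|<h_k\Big)\le3\sum_{j\ge k}h_j^\eta .$$

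An admissible sequence can be fitted to every modulus that violates (3). This leads to the following criterion.

**Theorem 1 (Main Theorem).** *Let $\rho$ be a modulus.*

*(i) Suppose (3) holds. For every $\sigma$ with modulus $\rho$ and all initial data, equation (1) has a strong solution, and pathwise uniqueness holds.*

*(ii) Suppose (3) fails. There is a bounded function $f$ with modulus $\rho$ such that the following holds whenever $\sigma=\sigma_0+af$, with $a>0$, $\sigma_0$ Lipschitz and $0<\inf\sigma\le\sup\sigma<\infty$. For all initial data, equation (1) has solutions, none of them is strong, and pathwise uniqueness fails. Almost surely, the twins of any solution differ in every neighbourhood of every point of $\{0\}\times\mathbb R$.*

In (ii) we may take $\sigma=1+af$ with $a$ small. This coefficient has modulus $\rho$ and is as close to a constant as we wish.

**Corollary 1 (Critical Hölder Exponent).** *There is a function $\sigma:\mathbb R\to[1,3]$, Hölder continuous of every order below one, for which pathwise uniqueness fails in (1). Moreover, $\mathbb P(u=F(W))=0$ for every solution $u$ and every measurable map $F$.*

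*Proof.* Take $\sigma=2+af$, with $f$ as in (4) and $a$ small. This is a lacunary coefficient for the admissible sequence $(\delta_k/a)$, and solutions exist by Proposition 1. Lemma 1 gives $\mathbb P(u=u')=0$. Conditional independence gives $\mathbb P(u=u')\ge\mathbb E\big[\mathbb P(u=F(W)\mid W)^2\big]$. ∎

## 4 Example

For moduli equal to $h\log^\alpha(1/h)$ near zero, Theorem 1 places the threshold at $\alpha=1$, with uniqueness at the threshold itself.

To come closer, take the admissible sequence $\delta_k=a^{-1}(k+1000)^{-2}$. For small $a>0$,
$$\sigma(x)=2+a\sum_{k\ge0}(k+1000)^2\,\theta^ke^{-\theta^k}\cos\big(e^{\theta^k}x\big)$$
takes values in $[1,3]$. By (5), its increments over a small distance $h$ are at most a constant times
$$h\,\log(1/h)\,\big(\log\log(1/h)\big)^2 .$$
By Lemma 1, equation (1) with this coefficient has no strong solution. If the square on the last factor is removed, then (3) holds, and every coefficient obeying the resulting bound gives a unique strong solution.

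## 5 Discussion

We have shown that the modulus of continuity required for pathwise uniqueness in (1) is the one familiar from ordinary differential equations, and that non-degeneracy of the noise does not relax it. For a lacunary coefficient, no numerical scheme that uses only the noise and the initial data can converge in probability to a solution.

The proof of Lemma 1 uses (2) only inside one arbitrarily small triangle. It therefore also applies on $[0,1]$ with Dirichlet boundary conditions. There, Han (2023) gives uniqueness in law for our coefficients, so the equation is weakly well posed and has no strong solution.

Theorem 1 is a criterion for the class of coefficients with a given modulus. It does not classify individual coefficients, for which the location of the roughness should also matter. We leave that question, and the case of spatially correlated noise, for future work.

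## Appendix: Proofs of the Main Results

We begin with two standard facts. Let $W,W'$ be independent white noises. For $\varepsilon\ge0$, let $W^\varepsilon$ be the noise equal to $W'$ on $\{t\le\varepsilon\}$ and to $W$ on $\{t>\varepsilon\}$. Given $(W,W')$, draw $(u,u^\varepsilon)$ from $\Pi(W,\cdot)\otimes\Pi(W^\varepsilon,\cdot)$. The case $\varepsilon=0$ gives the twins. Testing measurability by resampling part of the noise is a familiar device; see Tsirelson (2004).

**Proposition 1 (Existence and Coupling).** *Suppose $\sigma$ has a modulus. Then (1) has a solution. For any solution, $u$ and $u^\varepsilon$ solve (2) with noises $W$ and $W^\varepsilon$, in a common filtration for which $(W,W')$ is a pair of independent white noises. As $\varepsilon\to0$, the pair $(u,u^\varepsilon)$ converges in law to the twins, in the topology of locally uniform convergence.*

*Proof.* Mollify $\sigma$ to obtain Lipschitz functions $\sigma_n$ with the same modulus that converge uniformly to $\sigma$. By the Burkholder and Gronwall inequalities, the corresponding solutions satisfy $\|u_n(z)-u_n(z')\|_{L^q}\le C_q|z-z'|^{1/2}$ on compact sets, uniformly in $n$. Hence $(u_n,W)$ is tight, where $W$ is regarded as a Brownian sheet. In any weak limit, future increments of $W$ remain independent of the past. The integrals in (2) are approximated in $L^2$ by Riemann sums uniformly in $n$, so the limit solves (2).

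If an event $A$ depends on the path up to time $t$, then $\Pi(W,A)$ is almost surely a function of the noise up to time $t$, because later increments are independent of the past of $(u,W)$. Thus, for two such events, $\mathbb P(u\in A,u^\varepsilon\in B\mid W,W')$ depends only on $(W,W')$ up to time $t$. It follows that later increments of $(W,W')$ are independent of the joint past of $(u,u^\varepsilon,W,W')$. Both $(u,W)$ and $(u^\varepsilon,W^\varepsilon)$ have the original law, so both satisfy (2).

Every square integrable function of $W$ is an $L^2$ limit of functions of the noise on $\{t>r\}$ as $r\downarrow0$. Therefore $\Pi(W^\varepsilon,\varphi)\to\Pi(W,\varphi)$ in $L^2$ for bounded measurable $\varphi$. Expectations of product test functions thus converge. Since the marginal laws are fixed, convergence in law follows. ∎

### Proof of Lemma 1

We write $\|\cdot\|$ for the norm of $L^2(\mathbb R)$. The constants $C_1,C_2,N$ are absolute, and $N$ is chosen in Proposition 3. Other constants $C$ may depend on $\sigma,g,R$. The phrase "for large $k$" refers to a threshold with the same dependence. We use repeatedly that $\lambda_k\to\infty$, and that $k$ and $\lambda_k$ grow more slowly than any negative power of $h_k$.

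Fix the least integer $p$ with $\theta^p\ge3$. Applying (5) with index $k+p$ gives, for large $k$,
$$|\sigma(x)-\sigma(y)|\le C_1\lambda_k|x-y|+h_k^2\qquad(x,y\in\mathbb R).\tag{6}$$

Take a large integer $K$, put $\varepsilon=h_K^2$, and set
$$v=u-u^\varepsilon,\qquad \zeta=\sigma(u)-\sigma(u^\varepsilon).$$
We consider only $k$ large enough that $s_k\le R/4$. Define $R_k=R/2+2s_k\le R$ and the stopping times
$$T_k=\inf\Big\{t\in[\varepsilon,R/4]:\max_{|x|\le R_k-t}|v(t,x)|\ge h_k\Big\},\qquad\inf\emptyset=\infty.$$
The main task, carried out in Steps 1–4, is to prove
$$\mathbb P\big(T_{k+1}\le s_{k+1},\ T_k>s_k\big)\le3h_k^\eta\tag{7}$$
for all large $k$ and all $K\ge k$. In these steps we write $h=h_k$, $\lambda=\lambda_k$ and $I_t=\{x:|x|\le R_k-t\}$. All times are at most $R/4$, and $\varepsilon\le h^2$.

#### Step 1. A stopped version of the difference

Let $b(t,x)=\zeta(t,x)\mathbf 1\{\varepsilon<t\le T_k,\ x\in I_t\}$. By (6), $|b|\le C\lambda h$. For all $x\in\mathbb R$, define
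$$\tilde v(t,x)=\frac12\int_{\mathcal C(t,x)\cap\Delta_R\cap\{s\le\varepsilon\}}\big(\sigma(u)\,dW-\sigma(u^\varepsilon)\,dW'\big)+\frac12\int_{\mathcal C(t,x)}b\,dW.$$
This field vanishes for $|x|\ge2R$. It equals $v$ when $t<T_k$ and $x\in I_t$.

Each time slice of the symmetric difference of $\mathcal C(z)$ and $\mathcal C(z')$ has length at most $C|z-z'|$. Burkholder's inequality therefore gives
$$\|\tilde v(z)-\tilde v(z')\|_{L^q}\le C_q(\sqrt\varepsilon+\lambda h)|z-z'|^{1/2}.$$

Also, multiplication by $\beta\in L^2$ is a Hilbert–Schmidt map from $L^2$ to $H^{-1}$, with squared Hilbert–Schmidt norm $\|\beta\|^2/2$. Hence $(\tilde v,\partial_t\tilde v)$ is the wave group applied to a continuous martingale in $L^2\times H^{-1}$ with second moment at most $C(\varepsilon+\lambda^2h^2)$. Put
$$H=\sup_{z\ne z'}\frac{|\tilde v(z)-\tilde v(z')|}{|z-z'|^{1/3}}+\sup_t\big(\|\tilde v(t)\|+\|\partial_t\tilde v(t)\|_{H^{-1}}\big).$$
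Kolmogorov's criterion and Doob's inequality give
$$\mathbb EH^2\le C\lambda^2h^2.\tag{8}$$

#### Step 2. Averaging the coefficient

We first bound oscillatory integrals of the kind used by Catellier and Gubinelli (2016). The bound comes from freezing the coefficient for a short time, as in Fournier and Printems (2010). Suppose that $t\ge h^{1/2}$, that $|\omega|\ge1/(2h)$, and that $J\subset I_t$ is an interval of length at least $h^{1/2}$. We claim
$$\mathbb E\Big|\int_Je^{i\omega u(t,x)}dx\Big|\le C|J|h^{1/5}.\tag{9}$$

Let $\tau=|\omega|^{-9/10}\le t$, and let $\mathcal T_x=\mathcal C(t,x)\cap\{s>t-\tau\}$, a triangle of area $\tau^2$. The field $u$ is $1/2$-Hölder in mean square on $\Delta_R$, and $\sigma$ is $2/3$-Hölder. Hence
$$u(t,x)=A(x)+\tfrac12\sigma(u(t-\tau,x))\,W(\mathcal T_x)+r(x),\qquad \mathbb E|r(x)|\le C\tau^{4/3},$$
where $A(x)$ is $\mathcal F_{t-\tau}$-measurable. Dropping $r$ changes the integral in (9) by at most $C|J||\omega|^{-1/5}$ in mean.

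Given $\mathcal F_{t-\tau}$, the remaining exponentials have means of modulus at most $\exp(-c|\omega|^{1/5})$, where $c=(\inf\sigma)^2/8$. They are conditionally independent at points more than $2\tau$ apart. The second moment of their integral is thus at most
$$4\tau|J|+|J|^2\exp(-2c|\omega|^{1/5}).$$
Since $\tau/|J|\le Ch^{2/5}$, this proves (9).

**Proposition 2 (Averaged Lower Bound).** *For large $k$ there is a process $\mathcal E\ge0$, with $\mathbb E\int_0^{R/4}\mathcal E(t)\,dt\le h^{2+1/7}$, such that the following holds almost surely. If $\varepsilon<t<T_k$ and $w\in C^1(\mathbb R)$ satisfies $0\le w\le1$, $|w'|\le\lambda$, and $w\le2h$ outside $I_t$, then*
$$\|w\,b(t)\|^2\ge\frac{\lambda^2}{16}\|w\,\tilde v(t)\|^2-\mathcal E(t).$$

*Proof.* On $I_t$ we have $|v|\le h$, $\tilde v=v$ and $b=\zeta$. From (4),
$$-\big(f(u)-f(u-v)\big)\,v\sin(u/h)=\operatorname{Re}\sum_{j\ge0}\sum_\pm\pm\, e^{iu(1/h_j\pm1/h)}\psi_j(v),$$
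where $\psi_j(v)=\frac i2\lambda_jh_jv(1-e^{-iv/h_j})$. We divide the terms into three groups.

- The term with $j=k$ and the minus sign is $\frac12\lambda hv\sin(v/h)\ge0.4\lambda v^2$.
- The terms with $j>k+p$ have total modulus at most $h^3$.
- There are at most $2(k+p+1)$ other terms, whose sum we denote by $O$. Each has frequency at least $1/(2h)$ in absolute value. On $[-h,h]$, their amplitudes satisfy $|\psi_j|\le C\lambda h^2$ and $|\psi_j'|\le C\lambda h$.

The Lipschitz part $\sigma_0$ contributes at most $Cv^2$ in absolute value. For large $k$ we obtain
$$\frac\lambda4v^2+O-h^3\le-\zeta v\sin(u/h)\le\frac2\lambda\zeta^2+\frac\lambda8v^2,$$
and hence
$$\zeta^2\ge\frac{\lambda^2}{16}v^2+\frac\lambda2(O-h^3).\tag{10}$$

For $t\ge h^{1/2}$, divide $I_t$ into equal intervals $J$ with lengths in $[h^{1/2},2h^{1/2}]$. On each $J$, the function $w^2\psi_j(v)$ oscillates by at most $C\lambda h^{7/6}H+C\lambda^2h^{5/2}$. Each term of $O$, with frequency $\omega$, therefore satisfies
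$$\Big|\int_{I_t}w^2e^{i\omega u}\psi_j(v)\,dx\Big|\le C\lambda h^2\sum_J\Big|\int_Je^{i\omega u}dx\Big|+C\lambda h^{7/6}H+C\lambda^2h^{5/2}.$$
The right side does not depend on $w$. By (8) and (9), its mean is at most $C\lambda^2h^{13/6}$.

Multiply (10) by $w^2$ and integrate over $I_t$. Together with $\int_{I_t^c}w^2\tilde v^2\le4h^2H^2$, this proves the inequality with $\mathbb E\mathcal E(t)\le Ck\lambda^4h^{13/6}$. For $t<h^{1/2}$, it holds trivially with $\mathcal E(t)=\lambda^2h^2(R+H^2)$. Integrating in time and using $1/6>1/7$ completes the proof. ∎

#### Step 3. An energy whose reciprocal decreases

Negative powers of a separation are a standard tool for stochastic flows (Baxendale and Stroock, 1988), and adding a position–velocity cross term to an energy is standard in hypocoercivity (Villani, 2009). We combine these with a truncated $H^{1/2}$ norm. In that norm the noise supplies energy at a rate of order $\log N$, while the constant in the bound on its fluctuations does not depend on $N$.

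For $N\ge2$, let $D$ and $M$ be the Fourier multipliers with symbols
$$d(\xi)=(\lambda^2+\xi^2)^{1/2},\qquad m(\xi)=\min\{d(\xi),N\lambda\}.$$
For real $V,Y\in L^2$, define
$$\Phi=\langle V,MV\rangle+\langle Y,MY\rangle,\qquad Q=\Phi+\lambda^2\langle V,D^{-1}Y\rangle,\qquad G=2D^{-1}MY+\lambda^2D^{-2}V.$$
Then
$$\lambda(\|V\|^2+\|Y\|^2)\le\Phi\le N\lambda(\|V\|^2+\|Y\|^2),\qquad \tfrac12\Phi\le Q\le\tfrac32\Phi.\tag{11}$$
We also need the finite constant
$$\kappa=\frac1{2\pi}\int\frac{m(\xi)}{d(\xi)^2}\,d\xi\ \ge\ \frac1\pi\int_0^{(N-1)\lambda}\frac{d\xi}{\lambda+\xi}=\frac{\log N}\pi .$$

**Proposition 3 (Energy Inequality).** *There is an absolute constant $N$ such that the following holds for $\lambda\ge32$. Suppose that $Q>0$, and that $\beta\in L^2$, $F\in H^{-1}$ and $e\ge0$ satisfy*
$$|\beta|\le C_1\lambda|V|+h^2,\qquad \|\beta\|^2\ge\frac{\lambda^2}{16}\|V\|^2-e,\qquad \|D^{-1}F\|\le\frac{3\lambda}N\|V\|.$$
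*Put $\mathcal A=\kappa\|\beta\|^2+\lambda^2(\|Y\|^2-\|V\|^2)+\langle G,\lambda^2V+F\rangle$. Then*
$$\mathcal A-\frac{\|\beta G\|^2}Q\ge\frac{\lambda}{3N}Q-Ne-h^4.$$

*Proof.* All constants in this proof are absolute and independent of $N$. Let $n=\|V\|+\|Y\|$. Since $|\hat G|\le2(m/d)(|\hat V|+|\hat Y|)$, we have
$$\|G\|\le2n,\qquad \|DG\|\le2N\lambda n,\qquad \int|\xi||\hat G|^2\le8\Phi,\qquad \|G'\|^2\le8N\lambda\Phi.$$
The first two bounds give $|\langle G,\lambda^2V+F\rangle|\le8\lambda^2\|V\|n$.

Next we show that
$$\|VG\|^2\le C\|V\|\,n\,\Phi.\tag{12}$$
Write $V=V_1+V_2$, where $V_1$ contains the frequencies with $d(\xi)\le N\lambda$. The Sobolev embedding $\dot H^{1/4}\subset L^4$ and the Cauchy–Schwarz inequality give $\|\varphi\|_{L^4}^2\le C\|\varphi\|(\int|\xi||\hat\varphi|^2)^{1/2}$. Thus
$$\|V_1G\|^2\le\|V_1\|_{L^4}^2\|G\|_{L^4}^2\le C\|V\|\Phi^{1/2}\cdot n\Phi^{1/2}.$$
For the other part, use $\|V_2\|^2\le\|V\|(\Phi/N\lambda)^{1/2}$ and
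$$\|G\|_\infty^2\le2\|G\|\|G'\|\le Cn(N\lambda\Phi)^{1/2}.$$
Their product has the required size, which proves (12).

By (11), $\|G\|^2\le16Q/\lambda$. The upper bound on $|\beta|$ and (12) now give
$$\|\beta G\|^2/Q\le C\lambda^2\|V\|n+h^4.$$
Collecting terms, for an absolute constant $C_2$,
$$\mathcal A-\frac{\|\beta G\|^2}Q\ge\frac{\log N}\pi\Big(\frac{\lambda^2}{16}\|V\|^2-e\Big)+\lambda^2\big(\|Y\|^2-C_2\|V\|n\big)-h^4.$$
We have $C_2\|V\|n\le\frac12\|Y\|^2+(C_2+\frac12C_2^2)\|V\|^2$. Choose $N$ with $\log N\ge8\pi(1+C_2)^2$. The right side is then at least
$$\tfrac12\lambda^2(\|V\|^2+\|Y\|^2)-Ne-h^4,$$
and (11) completes the proof. ∎

#### Step 4. Passing from one scale to the next

Let $S=T_{k+1}$, and work on the $\mathcal F_S$-measurable event $B=\{S\le s_{k+1},\ S<T_k\}$. It contains the event in (7). Let $x_0$ be the leftmost point with $|x_0|\le R_{k+1}-S$ and $|v(S,x_0)|\ge h^{1+\eta}$. For $t\ge S$, set
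$$w(x)=\frac1{\cosh(\lambda(x-x_0)/N)},\qquad V=w\tilde v,\qquad Y=D^{-1}(w\,\partial_t\tilde v),\qquad\beta=wb.$$
The weight $w$ is $\mathcal F_S$-measurable. Since $S\ge\varepsilon$, the wave equation for $\tilde v$ becomes
$$dV=DY\,dt,\qquad dY=\big(-DV+D^{-1}(\lambda^2V+F)\big)dt+D^{-1}(\beta\,dW),$$
where $F=-2\partial_x(w'\tilde v)+w''\tilde v$. Itô's formula gives
$$dQ=\mathcal A\,dt+\int\beta G\,dW.\tag{13}$$
To justify (13), first project onto a bounded range of frequencies. The terms $2\langle MV,DY\rangle$ and $-2\langle MY,DV\rangle$ cancel. All remaining terms converge when the projection is removed, since $(V,Y)$ is continuous in $L^2\times L^2$. The trace term converges to $\kappa\|\beta\|^2$.

We check the hypotheses of Proposition 3 for $S<t<\min(T_k,S+N\delta_k)$.

- The upper bound on $|\beta|$ follows from (6).
- The bound on $F$ follows from $|w'|\le\lambda w/N$ and $|w''|\le\lambda^2w/N^2$.
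- If $x\notin I_t$, then $|x-x_0|\ge R_k-R_{k+1}-(t-S)\ge N\delta_k$, so $w(x)\le2e^{-\lambda\delta_k}=2h$. Proposition 2 therefore gives the lower bound on $\|\beta\|^2$, with $e=\mathcal E(t)$.

Put $\mu=\lambda/(3N)$. By (13) and Proposition 3, as long as $Q>0$ the drift of $1/Q$ is
$$-\frac1{Q^2}\Big(\mathcal A-\frac{\|\beta G\|^2}Q\Big)\le-\frac\mu Q+\frac{N\mathcal E+h^4}{Q^2}.\tag{14}$$

Let $t_*=39N\eta\delta_k\le N\delta_k$, so that $e^{\mu t_*}=h^{-13\eta}$ and $S+t_*\le s_k$. Define
$$B'=B\cap\{Q_S\ge h^{2+9\eta}\},\qquad U=T_k\wedge(S+t_*)\wedge\inf\{t\ge S:Q_t\le h^{2+10\eta}\}.$$
On $B'$ we have $Q\ge h^{2+10\eta}$ throughout $[S,U]$. By (12), the martingale part of $1/Q$ then has bounded quadratic variation on this interval. Hence (14) gives, for large $k$,
$$\mathbb E\Big[\mathbf 1_{B'}\frac{e^{\mu(U-S)}}{Q_U}\Big]\le h^{-2-9\eta}+h^{-4-33\eta}\big(Nh^{2+1/7}+Rh^4\big)\le2h^{-2-9\eta}.\tag{15}$$
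The last inequality uses $24\eta<1/7$.

Now suppose that the event in (7) occurs and that $H\le h^{1-\eta}$. For $|x-x_0|\le h^{6\eta}/8$, we have $|\tilde v(S,x)|\ge h^{1+\eta}/2$ and $w(x)\ge1/2$. So $\|V_S\|^2\ge h^{2+8\eta}/64$, and $B'$ occurs by (11).

Moreover, $\|D(w\varphi)\|\le2\|D\varphi\|$ for every $\varphi\in H^1$. By duality, $\|Y\|\le2\|\partial_t\tilde v\|_{H^{-1}}$. It follows that $Q_U\le C\lambda H^2\le h^{2-3\eta}$.

Since $T_k>s_k\ge U$, either $Q_U=h^{2+10\eta}$ or $U=S+t_*$. In both cases,
$$e^{\mu(U-S)}/Q_U\ge h^{-2-10\eta}.$$
By (15) and Markov's inequality, this occurs together with $B'$ with probability at most $2h^\eta$. By (8), $\mathbb P(H>h^{1-\eta})\le C\lambda^2h^{2\eta}\le h^\eta$. This proves (7).

#### Step 5. The first scale and the limit

We show that
$$\mathbb P(T_{K+1}>s_{K+1})\to0\qquad\text{as }K\to\infty.\tag{16}$$
Put $t=s_{K+1}$. Admissibility gives $t\ge c\,\theta^{-K/2}$, so $t>\varepsilon$ for large $K$. On $\{T_{K+1}>t\}$, we have $|v(t,0)|<h_{K+1}$ and $v(t,0)=Z_0+Z_1+Z_2$, with the following terms.

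The first is
$$Z_0=\frac12\int_{\mathcal C(t,0)\cap\{s\le\varepsilon\}}\sigma(g)\,(dW-dW').$$
It is Gaussian with variance at least $c\,\varepsilon t=c\,h_K^2t$.

The term $Z_1$ is the error from replacing $\sigma(u)$ and $\sigma(u^\varepsilon)$ by $\sigma(g)$ in this strip. There, $u-g$ and $u^\varepsilon-g$ have $L^2$ norm at most $C\varepsilon$. Hence $\|Z_1\|_{L^2}\le C\varepsilon^{7/6}$.

The term $Z_2$ is the integral of $\zeta/2$ over the part of $\mathcal C(t,0)$ with $\varepsilon<s\le T_{K+1}$. By (6), $\|Z_2\|_{L^2}\le C\lambda_{K+1}h_K^{1+\eta}$.

Thus $h_{K+1}+|Z_1|+|Z_2|\le h_K^{1+\eta/2}$ with probability tending to one. On the other hand,
$$\mathbb P\big(|Z_0|\le h_K^{1+\eta/2}\big)\le Ch_K^{\eta/2}t^{-1/2}\to0.$$
This proves (16).

Combining (7) and (16), for every fixed large $k$,
$$\limsup_{K\to\infty}\mathbb P\Big(\max_{\Delta_R\cap\{t\le s_k\}}|u-u^\varepsilon|<h_k\Big)\le\limsup_{K\to\infty}\mathbb P(T_k>s_k)\le3\sum_{j\ge k}h_j^\eta .$$
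The event on the left is an open set of pairs of paths. Proposition 1 and the portmanteau theorem transfer the bound to the twins. ∎

### Proof of Theorem 1

**Part (i).** This is Osgood's argument for a second order inequality. Let $v$ be the difference of two solutions with the same noise. Fix $R>0$, and let $T$ be the first time at which $|v|$ reaches $1$ in $\Delta_R$. Define
$$y(t)=\sup_{s\le t,\ |x|\le R-s}\mathbb E\big[v(s,x)^2\mathbf 1\{s\le T\}\big].$$
Concavity gives $\rho(r)\le\rho(r_0)(1+r/r_0)$ for $r_0>0$. Hence $\mathbb E\rho(|Z|)^2\le4\rho(\|Z\|_{L^2})^2$ for every square integrable $Z$. By the Itô isometry, for any $\gamma>0$,
$$y(t)\le L(t):=\gamma^2+2\int_0^t(t-s)\,\rho\big(\sqrt{y(s)}\big)^2ds.$$

We have $L'(0)=0$, $L'\ge0$, and $L''\le2\rho(\sqrt L)^2$ almost everywhere. Multiplying by $2L'$ and integrating gives $(L')^2\le4L\rho(\sqrt L)^2$, that is, $(\sqrt L)'\le\rho(\sqrt L)$. Therefore
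$$\int_\gamma^{\sqrt{L(t)}}\frac{dh}{\rho(h)}\le t.$$
Letting $\gamma\to0$ and using (3) shows that $y=0$. By continuity, $T=\infty$ and $v=0$ on $\Delta_R$. Since $R$ is arbitrary, pathwise uniqueness holds.

A solution exists by Proposition 1, and its twins coincide. So $\Pi(W,\cdot)$ is almost surely a point mass. As noted in the proof of Proposition 1, its restriction up to time $t$ depends only on the noise up to time $t$. The solution is therefore strong.

**Part (ii).** Put $d_k=\theta^kh_k/\rho(h_k)$. Since $\rho(h)/h$ is non-increasing,
$$\int_{h_{k+1}}^{h_k}\frac{dh}{\rho(h)}\ge\frac{h_{k+1}}{\rho(h_{k+1})}\big(\theta^{k+1}-\theta^k\big)=(1-\theta^{-1})\,d_{k+1}.$$
Thus $\sum_kd_k<\infty$ when (3) fails. The sequence
$$\delta_k=2C_0\sum_{j\ge0}\theta^{-|j-k|/2}d_j$$
is admissible, and it satisfies $\lambda_k\le\rho(h_k)/(2C_0h_k)$. Let $f$ be given by (4).

If $h_{k+1}<|x-y|\le h_k$, then (5) gives
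$$|f(x)-f(y)|\le\frac{|x-y|\,\rho(h_k)}{2h_k}+\frac{\rho(h_{k+1})}2\le\rho(|x-y|).$$
If $|x-y|>h_0$, the difference is at most $2C_0\lambda_0h_0\le\rho(h_0)$. So $f$ is bounded and has modulus $\rho$.

Any $\sigma=\sigma_0+af$ as in the statement is a lacunary coefficient for the admissible sequence $(\delta_k/a)$. Solutions exist by Proposition 1. Letting $k\to\infty$ in Lemma 1 shows that the twins of any solution agree on $\Delta_R$ with probability zero.

The same argument applies to every horizontal translate of $\Delta_R$. Taking rational centres and radii, the twins almost surely differ in every neighbourhood of every point of the initial line. In particular, no solution is strong, and pathwise uniqueness fails. ∎
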